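# Discounting Loads: $p$-Norm Flows in Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

For every fixed $2<p<\infty$, we find a $(1+\epsilon)$-approximate minimum $p$-norm flow in an undirected graph with $m$ edges and arbitrary weights in expected $O(m\epsilon^{-2p})$ time. The flow meets the demands exactly and comes with vertex potentials that certify its cost. The best earlier bound we know of is $m^{1+o(1)}$. Our main tool is a Steiner tree, built in linear time, whose upper levels may distort the graph by a polynomial factor. These levels contain so few cuts that we can compensate by updating them more often.

## 1 Introduction

Many fast algorithms for flow problems begin by approximating the graph with a tree. Cohen, Miller, Pachocki, Peng and Xu [CMPPX14] showed that if the tree may have Steiner vertices, and large stretches are discounted, then it can be built in $O(m\log\log n)$ time. They were motivated by the hope that the flow problems themselves can be solved in $o(m\log n)$ time.

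Two problems on their list, minimum energy flow and undirected maximum flow, are the endpoints of one family. Given weights $w_e>0$ and vertex demands $b$ summing to zero, the *minimum $p$-norm flow problem* asks for a flow $f$ that meets $b$ and minimizes

$$\|f\|=\Big(\sum_e w_e|f_e|^p\Big)^{1/p}.$$

Minimum energy flow is the case $p=2$, and maximum flow is the limit $p\to\infty$. We approximate every problem strictly between them in linear time.

**Theorem 1.1.** *Fix $2<p<\infty$. There is a randomized algorithm that takes a connected undirected graph with $m$ edges, positive weights, a demand $b$, and $0<\epsilon\le1$. It returns a flow that meets $b$ exactly and costs at most $1+\epsilon$ times the optimum, together with vertex potentials certifying this bound. The output is always correct, and the expected running time is $O(m\epsilon^{-2p})$.*

The hidden constant depends only on $p$. In particular, it does not depend on the range of the weights.

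Section 2 fixes notation, and Section 3 defines our trees and outlines the algorithm. Section 4 builds the trees. Section 5 uses them twice, first to compute potentials and then to turn the potentials into an exact flow.

We work in the RAM model with unit-cost real arithmetic, fixed real powers, and uniform random numbers. Our result falls short of the full hope of [CMPPX14]. It covers neither endpoint, as the constant blows up both when $p\to2$ and when $p\to\infty$. Its dependence on $1/\epsilon$ is also polynomial rather than logarithmic.

### 1.1 Related Works

Adil et al. [AKPS19] introduced iterative refinement for $p$-norms. Kyng et al. [KPSW19] combined it with tree-based preconditioning to solve the unit-weight problem in about $m^{1+O(1/\sqrt p)}$ time. Chen et al. [CKLPPS22] obtained $m^{1+o(1)}$ time for polynomially bounded weights. These algorithms reach high accuracy, which ours does not. For fixed $\epsilon$, however, we know of no earlier bound as low as $O(m\log n)$ for any $p>2$.

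At $p=2$, Jambulapati and Sidford [JS21] solve Laplacian systems in $m(\log\log n)^{O(1)}\log(1/\epsilon)$ time. At $p=\infty$, the almost-linear algorithms of [She13, KLOS14] were made nearly linear by Peng [Pen16], and recent work lowers the number of logarithmic factors [FLL25, Vau26]. Spanning trees with optimal logarithmic stretch have recently been constructed in polynomial time [Haj26].

We borrow several ideas.

- Balancing edge loads by multiplicative weights is due to Räcke [Räc08], and Madry [Mad10] applied it to partial contractions. Englert et al. [EGK+10] applied it to maps onto terminals.
- Our map onto terminals is the rounding of Călinescu, Karloff and Rabani [CKR04].
- Keeping forests while sampling the other edges, and analyzing this by counting cuts, follows Benczúr and Karger [BK96] and Fung et al. [FHHP11].
- Sampling edges by stretch follows [KMP11], and asking a preconditioner to work only in expectation follows [CKPPR14].
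- Our iteration is stochastic mirror descent [NY83], with coarse levels visited more often, as in a multigrid W-cycle.

### 1.2 Applications

With $q=p/(p-1)$, the dual problem is the graph $q$-Laplacian equation. Lemma 3.4 solves it to any constant relative accuracy in linear time, for every $1<q<2$.

Theorem 1.1 also comes close to maximum flow in the following sense. Suppose $b$ can be routed within capacities $c_e$, and fix $\epsilon,\gamma\in(0,1)$. Applying the theorem with $w_e=c_e^{-p}$ and accuracy $\epsilon/3$ gives $\sum_e|f_e/c_e|^p\le(1+\epsilon/3)^pm$. For a large enough constant $p$, we therefore route $b$ exactly in linear time while exceeding $(1+\epsilon)c_e$ on at most $\gamma m$ edges.

## 2 Background

Graphs are connected and may have parallel edges. Loops created by contraction are deleted. Logarithms have base 2, and $C$ denotes a constant that depends only on $p$ and may change from line to line.

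Let $q=p/(p-1)\in(1,2)$. It is convenient to use the weights $u_e=w_e^{1-q}$, so that $\|f\|^p=\sum_eu_e^{1-p}|f_e|^p$. From now on, "weight" means $u_e$. For a vertex set $S$, let $\partial S$ be the set of edges leaving $S$, and let $\mathrm{cut}_G(S)$ be their total weight.

Orient the edges arbitrarily. For potentials $\phi$ on the vertices, let $\nabla_e\phi$ be the drop along $e$, and put

$$\mathcal E_G(\phi)=\sum_eu_e|\nabla_e\phi|^q,\qquad \|\phi\|_G=\mathcal E_G(\phi)^{1/q}.$$

By duality, the optimal cost is $\mathrm{OPT}_G(b)=\max_\phi b^T\phi/\|\phi\|_G$. This ratio is the certificate in Theorem 1.1.

Let $\mathcal V=\mathrm{OPT}_G(b)^p$ and $\psi(t)=|t|^{q-1}\operatorname{sgn}t$. Define

$$\Phi(\phi)=\tfrac1q\mathcal E_G(\phi)-b^T\phi,\qquad f(\phi)_e=u_e\psi(\nabla_e\phi).$$

If $\phi^*$ minimizes $\Phi$, then $f^*=f(\phi^*)$ is the optimal flow, $\mathcal E_G(\phi^*)=\mathcal V$, and $\Phi(\phi^*)=-\mathcal V/p$. We write $\mathrm{gap}(\phi)=\Phi(\phi)-\Phi(\phi^*)$.

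**Fact 2.1.** *For every $\phi$:*

1. $\|f(\phi)-f^*\|^p\le C\,\mathrm{gap}(\phi)$.
2. $\mathcal E_G(\phi)\le C(\mathcal V+\mathrm{gap}(\phi))$.
3. *If $\mathrm{gap}(\phi)<\mathcal V/p$, then $b^T\phi/\|\phi\|_G\ge(\mathcal V-p\,\mathrm{gap}(\phi))^{1/p}$.*

**Proof.** The gap is the $u$-weighted sum of the Bregman divergences of $|t|^q/q$ between $\nabla_e\phi$ and $\nabla_e\phi^*$. Each of these equals the divergence of the conjugate $|t|^p/p$ between $\psi(\nabla_e\phi^*)$ and $\psi(\nabla_e\phi)$. As $p\ge2$, that divergence is at least a constant times the $p$-th power of the difference, which gives Part 1. Part 2 follows from $b^T\phi\le\mathcal V^{1/p}\|\phi\|_G$ and Young's inequality. Part 3 follows by minimizing $\Phi(t\phi)$ over $t>0$. ∎

We sometimes need bounded degrees. The *split graph* $\hat G$ replaces each vertex of degree $d$ by a path of $d$ copies, one for each incident edge. The path edges have weight $(2m)^3u_{\max}$. We identify each vertex with its first copy. The graph $\hat G$ has maximum degree at most 3, at most $2m$ vertices, and at most $3m$ edges.

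**Fact 2.2.** *A flow meeting $b$ in $\hat G$ restricts to a flow meeting $b$ in $G$ of no greater cost, and $\mathrm{OPT}_{\hat G}(b)\le2\,\mathrm{OPT}_G(b)$. Also, $\mathrm{cut}_G(S\cap V(G))\le\mathrm{cut}_{\hat G}(S)$ for every $S\subseteq V(\hat G)$.*

**Proof.** The first claim is immediate. Extending a flow $f$ from $G$ puts at most $m\,u_{\max}^{1/q}\|f\|$ on each path edge. These edges add at most $(2m)^{p+1-3(p-1)}\|f\|^p\le\|f\|^p$ to the $p$-th power of the cost. Finally, either $S$ cuts a path edge, which outweighs all of $G$, or the two cuts coincide. ∎

We use the following published tools.

- Maximum spanning forests can be found in expected linear time [KKT95].
- After linear preprocessing, lowest common ancestors [HT84] and samples from a given discrete distribution [Vos91] take constant time.
- Rosenthal's inequality [Ros70] states that independent mean-zero variables satisfy

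$$\mathbb E\Big|\sum_iX_i\Big|^p\le C\Big(\sum_i\mathbb EX_i^2\Big)^{p/2}+C\sum_i\mathbb E|X_i|^p.$$

## 3 Overview

Consider a rooted tree with the vertices of $G$ placed at some of its nodes. For a non-root node $x$, let $S_x$ be the set of vertices at or below $x$. Its *load* is $d_x=\mathrm{cut}_G(S_x)$.

An edge lies in $\partial S_x$ exactly when $x$ is on the tree path between its endpoints and is not their lowest common ancestor. Hence all loads can be computed in linear time. So can the sums $\sum_{x:\,e\in\partial S_x}t_x$ for all edges $e$, given any numbers $t_x$.

Let $\mu_h=(h+2)^{C_1(h+1)}$, where $C_1\ge1$ is a constant chosen in Section 4.3. What matters is that $2^h\le\mu_h\le 2^{o(h^2)}$.

**Definition 3.1.** Consider a random tree as above in which each non-root node has a *level* and a *rank*. Both are nonnegative integers. Levels do not decrease towards the root, and a node's rank is at least its level. The tree is *discounted* if the following hold for all $h\ge0$.

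- **(T1)** At most $\mu_h2^{-h^2}m$ nodes have level at least $h$. Every path to the root contains at most $\mu_h$ nodes of level at most $h$, and each such node has $|S_x|\le2^{4(h+1)^2}$.
- **(T2)** The expected number of nodes of rank $h$ is at most $\mu_h2^{-h^2}m$.
- **(T3)** Every fixed $\phi$ can be written as a constant plus $\sum_xz_x\mathbf 1_{S_x}$, with coefficients that satisfy, for all $h$,
$$\mathbb E\sum_{x\text{ of rank }h}d_x|z_x|^q\le\mu_h2^{(q-1)h^2}\mathcal E_G(\phi).$$

By (T1), each vertex lies in at most $\mu_h$ sets of rank $h$. So each edge lies in at most $2\mu_h$ of their boundaries.

**Lemma 3.2.** *A discounted tree can be sampled in expected $O(m)$ time.*

At the top of the tree, the loss in (T3) is polynomial in $m$. We offset it by discounting the loads of rank $h$ by a factor $a_h^{q-1}$, and we pay for the discount by sampling each of those cuts $\rho_h$ times. For an accuracy $0<\eta\le1$ and a constant $C_2\ge1$, set

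$$a_h=(\mu_h^2/\eta)^{p-1}2^{h^2},\qquad \rho_h=\big\lceil C_2\,\eta^{-2}\mu_h^4\,2^{2h^2/p}\big\rceil .$$

We write $a_x$, $\rho_x$ and $\mu_x$ for the values at the rank of $x$.

**Lemma 3.3.** *For every fixed $\phi$ and every constant $c$:*

1. $\mathbb E\sum_xa_x^{1-q}d_x|z_x|^q\le2\eta\,\mathcal E_G(\phi)$.
2. $\sum_h\mu_ha_h\rho_h^{-p/2}\le2\eta/C_2$.
3. $\sum_h\rho_h\mu_h^c2^{-h^2}=O(\eta^{-2})$.

**Proof.** Since $(p-1)(q-1)=1$, we have $a_h^{1-q}=\eta\mu_h^{-2}2^{-(q-1)h^2}$. We also have $a_h\rho_h^{-p/2}\le\eta\mu_h^{-2}/C_2$. Parts 1 and 2 now follow from (T3) and $\sum_h1/\mu_h\le2$. The terms in Part 3 are $O(\eta^{-2}\mu_h^{c+4}2^{-(1-2/p)h^2})$, and these are summable because $p>2$. ∎

Part 3 is the reason the running time is linear. The algorithm has two stages. The first runs mirror descent on the coefficients of the sets $S_x$.

**Lemma 3.4.** *In expected $O(m\eta^{-2})$ time we can compute $\phi$ with $\mathbb E\,\mathrm{gap}(\phi)\le C\eta\mathcal V$.*

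By Fact 2.1, the flow $f(\phi)$ is then close to optimal, so the demand it leaves unmet is cheap to route. We can afford to route that demand with a large constant loss. The second stage does so on a smaller graph.

**Lemma 3.5.** *There is a constant $\Gamma$ for which the following holds. In expected $O(m)$ time we can sample a connected graph $G''$, with at most $m/40$ edges in expectation, and a map $r\mapsto r''$ from demands on $G$ to demands on $G''$. For every fixed demand $r$:*

1. $\mathbb E\,\mathrm{OPT}_{G''}(r'')\le\Gamma\,\mathrm{OPT}_G(r)$.
2. *Any flow $f''$ meeting $r''$ can be converted into a flow in $G$ that meets $r$ and costs at most $\Gamma(\|f''\|+\mathrm{OPT}_G(r))$.*

*Computing $r''$ and converting $f''$ take $O(m)$ time.*

## 4 From Local Clusterings to Discounted Trees

We build the tree from the bottom up, alternating two steps. Clustering reduces the number of vertices (Section 4.1), and sampling reduces the number of edges (Section 4.2). Section 4.3 assembles the tree.

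### 4.1 Clustering with Small Loads

Let $H$ have $n$ vertices and $m\ge k\ge2$ edges, and put $\sigma=k\lceil\ln k\rceil\le k^2$.

A *clustering* partitions the vertices into groups. It gives each group $D$ a representative $\mathrm{rep}(D)$, which need not lie in $D$. It also gives each vertex $v$ a path $P_v$ to the representative of its group. Define

$$\mathrm{load}(e)=\sum_{vv'\text{ joining different groups}}u_{vv'}\big([e\in P_v]+[e\in P_{v'}]\big).$$

We first bound a weighted average of the loads, using the following routine. Distances $d(\cdot,\cdot)$ are taken with respect to positive lengths $\ell$.

> **Cluster**$(H,\ell,k)$
>
> 1. Mark one fixed vertex and all vertices of degree more than $k$. Mark every other vertex independently with probability $1/k$.
> 2. Let $Z$ consist of the marked vertices, and the vertices with no marked vertex among their $\sigma$ nearest. Put $A_v=d(v,Z)$.
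> 3. Take a shortest path forest rooted at $Z$. Partition it into *pieces* as described below.
> 4. Pick $\beta$ uniformly from $[1/8,1/4]$ and give the vertices independent random priorities. Let $\mathrm{ctr}(v)$ be the vertex of highest priority within distance $\beta A_v$ of $v$.
> 5. Each piece $Q$ gives the group $\{v:\mathrm{ctr}(v)\in Q\}$, represented by the top of $Q$. The path $P_v$ follows a shortest path to $\mathrm{ctr}(v)$ and then the forest.

The pieces are formed from the leaves up. Each vertex $v$ receives a pending set of size at most $k$ from each child, and merges these sets one at a time. Whenever the union reaches size $k$, it becomes a piece with top $v$ and a new union is started. What remains, together with $v$, is the pending set of $v$. The pending set of a root becomes a piece whose top is that root.

There are at most $n/k+|Z|$ pieces, each of size at most $2k$. The path from a member of a piece to its top uses only parent edges of members of that piece.

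**Lemma 4.1.** *Cluster runs in $k^{O(1)}m$ time, and:*

1. *The expected number of groups is $O(m/k)$.*
2. *Each group has at most $2k\sigma$ vertices, and each $P_v$ has at most $3\sigma$ edges. Each edge is used by the paths of at most $\sigma+1$ groups.*
3. $\mathbb E\sum_e\ell_e\,\mathrm{load}(e)\le\alpha\sum_e\ell_eu_e$, *where $\alpha=O(\log k)$.*

**Proof.** A vertex has no marked vertex among its $\sigma$ nearest with probability at most $(1-1/k)^\sigma\le1/k$. So $\mathbb E|Z|=O(m/k)$, which gives Part 1.

Let $B_v=\{x:d(v,x)<A_v\}$. This set has at most $\sigma$ vertices, all of degree at most $k$. Dijkstra searches that stop at a marked vertex or after $\sigma$ vertices therefore implement the routine in $k^{O(1)}m$ time. The bound on $|B_v|$ also gives $|P_v|\le\sigma+2k\le3\sigma$.

The function $A$ is 1-Lipschitz. So if $A_v>0$ and $d(v,x)\le A_v/4$, then $A_x\ge3A_v/4$, and hence $v\in B_x$. If $A_v=0$, then $\mathrm{ctr}(v)=v$. Thus each vertex $x$ lies on the path from $v$ to $\mathrm{ctr}(v)$ for at most $\sigma$ vertices $v$. Each forest edge serves only one piece, so Part 2 follows.

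The path $P_v$ has length at most $A_v/4+A_{\mathrm{ctr}(v)}\le3A_v/2$. For Part 3, fix an edge $e=vv'$ with $A_v\le A_{v'}$. It suffices to show that

$$\Pr[\mathrm{ctr}(v)\ne\mathrm{ctr}(v')]\cdot(A_v+A_{v'})=O(\ell_e\log k).$$

This is clear if $\ell_e\ge A_v/8$. Otherwise, all candidates for either center lie in $B_v$. For $x\in B_v$, let $s_x\le t_x$ be the two numbers $d(v,x)/A_v$ and $d(v',x)/A_{v'}$. Then $t_x-s_x\le2\ell_e/A_v$. Sort $B_v$ by $s_x$.

If the centers differ, the vertex $x$ of highest priority in the union of the two balls lies in only one of them. So $\beta\in[s_x,t_x)$, and $x$ has higher priority than all vertices sorted before it. For the $i$-th vertex, this has probability at most $16\ell_e/(iA_v)$. Summing over $i\le\sigma$ completes the proof. ∎

Multiplicative weights turns this average bound into a bound for each edge. The number of rounds depends only on $k$, because we may give up on a few groups.

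**Lemma 4.2.** *In expected $k^{O(1)}m$ time we can sample a clustering with $O(m/k)$ groups of size at most $2k\sigma$ and paths of at most $3\sigma$ edges, such that $\mathbb E\,\mathrm{load}(e)=O(\log^2k)\,u_e$ for every edge $e$.*

**Proof.** Let $W=k^6$, and start with $\omega_e=1$ for all $e$. Run $W$ rounds of the following.

1. Call Cluster with $\ell_e=\omega_e/u_e$.
2. Call $e$ *overloaded* if $\mathrm{load}(e)>\alpha Wu_e$ or $\omega_e>W$. Break every group whose paths use an overloaded edge into singletons that represent themselves.
3. Using the new loads, multiply each $\omega_e$ by $1+\mathrm{load}(e)/(\alpha Wu_e)$.

Step 2 increases no load, and it leaves the overloaded edges with load zero. So $\omega_e\le2W$ throughout. As $1+t\ge2^t$ on $[0,1]$, the load of $e$ averaged over the rounds is at most $\alpha u_e\log(2W)$.

By Lemma 4.1, a round multiplies $\mathbb E\sum_e\omega_e$ by at most $1+1/W$, so this expectation stays below $3m$. By Markov's inequality and $\omega_e\ge1$, each round has at most $6m/W$ overloaded edges in expectation. Each of them creates at most $2k\sigma(\sigma+1)=O(k^5)$ singletons. So each round ends with $O(m/k)$ groups in expectation.

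Output the clustering of a uniformly random round. If it has more than twice this many groups, start over. The conditioning at most doubles the expected loads. ∎

### 4.2 Sampling without $\log n$

In linear time we cannot afford the usual oversampling by $\log n$. We only need to preserve the cuts of small sets, however, and even these may fail in a few places.

Let $k=2^L$ with $L\ge1$, and let $H$ have $n$ vertices and $m$ edges.

> **Sparsify**$(H,k)$
>
> 1. Let $E_0$ be the edge set. For $0\le r<L$, let $F_r$ be a maximum spanning forest of $E_r$, and form $E_{r+1}$ by keeping each edge of $E_r$ independently with probability $1/2$.
> 2. If $|E_L|>2m/k$, start over.
> 3. Return the graph $H^+$ with weights $u^+_e=u_e\big(\sum_{r<L}2^r[e\in F_r]+2^L[e\in E_L]\big)$, omitting the edges of weight zero.

**Lemma 4.3.** *Sparsify takes expected $O(m+nL)$ time and returns a connected graph with at most $nL+2m/k$ edges. Moreover:*

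1. $u_e^+\le2ku_e$ *and* $\mathbb Eu_e^+\le2(L+1)u_e$.
2. *The largest edge weight in a cut does not decrease.*
3. *For each constant $\tau$ there is a constant $C_\tau$ with the following property. For each $s\ge k$, some edges can be designated $s$-bad, each with probability at most $s^{-\tau}$. If $S$ has at most $s$ incident edges and none of them is $s$-bad, then*
$$\mathrm{cut}_H(S)\le C_\tau\log k\,\log s\cdot\mathrm{cut}_{H^+}(S).$$

**Proof.** An attempt passes Step 2 with probability at least $1/2$. So we may analyze a single attempt and then double all probabilities and expectations. Everything except Part 3 is now immediate, with Part 2 coming from $F_0$.

For Part 3, let $\gamma=1/(2L)$ and $\Lambda=C_\tau L\log(s)/2$. Fix $r$ and condition on $E_r$. For a threshold $\lambda$, let $E$, $F$ and $E'$ consist of the edges of $E_r$, $F_r$ and $E_{r+1}$ of weight at least $\lambda$. Then $F$ is a maximal forest of $E$.

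For a set $S$, let $N$, $t$ and $N'$ count the edges of $\partial S$ in $E$, $F$ and $E'$ respectively. Say that $S$ *fails* at $(r,\lambda)$ if

$$(1-\gamma)N>2N'+\Lambda t .$$

Failure requires $N\ge1$, and hence $t\ge1$. Since $N-2N'$ is a sum of $N$ independent signs, Hoeffding's inequality bounds the probability of failure by

$$\exp\big(-(\gamma N+\Lambda t)^2/(2N)\big)\le e^{-2\gamma\Lambda t}.$$

*Counting sets.* Fix a vertex $v$ and $t\ge1$. Consider the sets $S\ni v$ that are connected in $E$, have at most $s$ incident edges, and cut $t$ edges of $F$. We claim that there are at most $(s+1)^{2t}$ of them.

Explore $S$ from $v$. Examine the edges of $E$ incident to the discovered vertices one at a time, always preferring edges of $F$. When an edge leads to an undiscovered vertex, ask whether that vertex is in $S$. There are at most $s$ questions. Predict "yes" for edges of $F$ and "no" for the others.

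A wrong "yes" occurs at most $t$ times. When an edge outside $F$ is examined, the discovered set is a union of components of $F[S]$. So each wrong "no" discovers a new component. There are at most $t+1$ components, so this also occurs at most $t$ times. The positions of the wrong predictions determine $S$, which proves the claim.

*Bad edges.* Call $e$ $s$-bad if, for some $r$ with $e\in E_r$, there is a set that

- contains an endpoint of $e$ and has at most $s$ incident edges,
- is connected by the edges of $E_r$ of weight at least $u_e$, and
- fails at $(r,u_e)$.

Including the doubling, this has probability at most $4L\sum_{t\ge1}(s+1)^{2t}e^{-2\gamma\Lambda t}$. That is at most $s^{-\tau}$ when $C_\tau$ is large.

Now suppose that $S$ has at most $s$ incident edges and fails at some $(r,\lambda)$. The counts $N$, $t$ and $N'$ add up over the components of $E[S]$, so some component fails. Let $e$ be the lightest edge of $E$ incident to that component. Raising $\lambda$ to $u_e$ removes no edge incident to the component, so $e$ is $s$-bad.

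Thus a set as in Part 3 never fails. Write $u(\cdot)$ for total weight. Integrating over $\lambda$ gives

$$(1-\gamma)\,u(\partial S\cap E_r)\le2\,u(\partial S\cap E_{r+1})+\Lambda\,u(\partial S\cap F_r).$$

Chaining these inequalities and using $(1-\gamma)^L\ge1/2$ gives $\mathrm{cut}_H(S)\le2\Lambda\,\mathrm{cut}_{H^+}(S)$. ∎

### 4.3 From Clusterings to Trees

**Proof of Lemma 3.2.** It suffices to build the tree for $H_0=\hat G$. Indeed, a function on $G$ extends to the copies with the same energy, and by Fact 2.2, restricting the sets $S_x$ to $V(G)$ does not increase loads.

Below, $d_x$ is the load in $H_0$. We write $\tilde\mu_j$ for any factor of the form $(j+2)^{O(j+1)}$.

*The levels.* Let $k_j=2^{2j+1}$, so that $\prod_{i<j}k_i=2^{j^2}$, and let $\sigma_j=k_j\lceil\ln k_j\rceil$. Given $H_j$ with $m_j$ edges, cluster it by Lemma 4.2, contract the groups, and apply Sparsify to get $H_{j+1}$. Both calls use the parameter $k_j$. We stop at level $j$ if $m_j<k_j$ or if the clustering has only one group.

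We have $m_{j+1}\le Cm_j\log k_j/k_j$, and so $m_j\le\tilde\mu_j2^{-j^2}m$. The total expected time is $\sum_jk_j^{O(1)}m_j=O(m)$.

*The tree.* The nodes of level $j$ are the vertices of $H_j$. For a group $D$, form $H_D$ from $H_j$ by contracting everything outside $D$ to one vertex and merging parallel edges, adding their weights. Take a maximum spanning tree of $H_D$ rooted at the outside vertex. Identify that root with the node $D$ of level $j+1$. At the last level, use a maximum spanning tree of $H_j$ with parallel edges merged, rooted anywhere.

Groups have at most $2k_j^3$ members, and so does the last level. Hence a path to the root has at most $2k_j^3$ nodes of level $j$. For a node $x$ of level $j$, we get $|S_x|\le\prod_{i\le j}2k_i^3\le2^{4(j+1)^2}$. This gives (T1).

The set $S_x$ is a union of vertices of $H_j$, so we can define $c_x=\mathrm{cut}_{H_j}(S_x)$. The merged edge from $x$ to its parent is the heaviest merged edge of this cut. So $c_x$ is at most $k_j^{O(1)}$ times its weight.

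*The coefficients.* Let $\phi_0=\phi$ and $\phi_{j+1}(D)=\phi_j(\mathrm{rep}(D))$. This gives every node a value. Let $z_x$ be the value of $x$ minus the value of its parent. Then $\phi$ is a constant plus $\sum_xz_x\mathbf 1_{S_x}$.

Put $\mathcal E_j=\mathcal E_{H_j}(\phi_j)$. For $v\in D$, let $\Delta_v=\phi_j(v)-\phi_{j+1}(D)$, and define

$$X_j=\sum_{vv'\text{ joining different groups}}u_{vv'}\big(|\Delta_v|^q+|\Delta_{v'}|^q\big),$$

using the weights of $H_j$. Set $X_j=0$ at the last level, and set all quantities to zero beyond it.

Hölder's inequality along $P_v$ gives $X_j\le(3\sigma_j)^{q-1}\sum_e\mathrm{load}(e)|\nabla_e\phi_j|^q$. Conditioned on the earlier levels, Lemma 4.2 then gives

$$\mathbb EX_j\le Ck_j^{q-1}\log^3k_j\cdot\mathcal E_j .$$

In the contracted graph, $\phi_{j+1}$ has energy at most $3(\mathcal E_j+X_j)$. Sparsify multiplies this by $O(\log k_j)$ in expectation. By induction,

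$$\mathbb E(\mathcal E_j+X_j)\le\tilde\mu_j2^{(q-1)j^2}\mathcal E_0 .$$

Give the outside vertex of each $H_D$ the value $\phi_{j+1}(D)$. The energies of the graphs $H_D$ then sum to at most $\mathcal E_j+X_j$, and each $z_x$ is the drop along a distinct edge of one of them. The last level is the same, with $H_j$ in place of $H_D$. Therefore

$$\mathbb E\sum_{x\text{ of level }j}c_x|z_x|^q\le\tilde\mu_j2^{(q-1)j^2}\mathcal E_0.\tag{1}$$

*The ranks.* It remains to replace $c_x$ by $d_x$. Let $K$ be a positive integer with $(q-1)K^2\ge q+3$, and put $\tau=K^2$.

The edges of each $H_i$ are distinct edges of $H_0$. So a set $S_x$ of level $j$ has at most $s_j=3\cdot2^{4(j+1)^2}$ incident edges in each of $H_0,\dots,H_j$. By Part 2 of Lemma 4.3, we always have $d_x\le s_jc_x$.

Call a node $x$ of level $j$ *regular* if $d_x\le(C_\tau\log k_j\log s_j)^j\,c_x$. This factor has the form $\tilde\mu_j$. Give $x$ rank $j$ if it is regular, and rank $K(j+1)$ otherwise. All ranks can be computed in linear time.

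The regular nodes satisfy (T2) by the bound on $m_j$, and they satisfy (T3) by (1).

Now let $h=K(j+1)$. By Part 3 of Lemma 4.3, the set of an irregular node of level $j$ is incident to an edge that was $s_j$-bad in one of the first $j$ calls to Sparsify. Each such edge is incident to at most $4k_j^3$ sets of level $j$. So the expected number of these nodes is at most

$$\tilde\mu_j\,m\,s_j^{-\tau}\le\tilde\mu_j2^{-h^2}m.$$

By (1), their contribution to (T3) is at most

$$s_j\tilde\mu_j2^{(q-1)j^2}\mathcal E_0\le\tilde\mu_j2^{(q-1)h^2}\mathcal E_0 .$$

Each rank arises from at most two levels. So (T1)–(T3) hold once $C_1$ is large enough. ∎

## 5 Two-Stage Flow Construction

From now on we ignore the nodes with $d_x=0$, whose sets are empty or contain every vertex.

### 5.1 Finding Potentials

> **Potentials**$(G,b,\eta)$
>
> 1. Sample a discounted tree and set all $\theta_x=0$. At all times, $y_x=a_x|\theta_x|^{p-2}\theta_x$ and $\phi=\sum_xy_x\mathbf 1_{S_x}$.
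> 2. Let $\rho$ be the sum of $\rho_h$ over the ranks that occur. Repeat $\rho$ times:
>    - (a) Pick a rank $h$ with probability $\rho_h/\rho$.
>    - (b) For each node $x$ of rank $h$, draw $e=vv'\in\partial S_x$ with probability $u_e/d_x$, where $v\in S_x$. Put $g_x=b(S_x)/d_x-\psi(\phi(v)-\phi(v'))$.
>    - (c) Add $g_x/\rho_h$ to $\theta_x$ for each of these nodes.
> 3. Return $\phi$ as it was at the start of a uniformly random iteration.

**Proof of Lemma 3.4.** We first bound the gap, and then the running time.

*The gap.* Condition on the tree, and let $z_x$ be the coefficients of $\phi^*$. Define

$$\Psi=\sum_xd_x\Big(\frac{a_x}p|\theta_x|^p-z_x\theta_x+\frac{a_x^{1-q}}q|z_x|^q\Big),$$

and let $\Psi_0$ be its initial value. Young's inequality gives $\Psi\ge0$. Applying it with $a_x/2$ in place of $a_x$ gives

$$\sum_xd_x\frac{a_x}{2p}|\theta_x|^p\le\Psi+2\Psi_0.\tag{2}$$

Since $p>2$, we have $\frac1p|\theta+t|^p\le\frac1p|\theta|^p+|\theta|^{p-2}\theta t+C(|\theta|^{p-2}t^2+|t|^p)$. For $t=g/\rho_h$, Young's inequality bounds $\rho_h$ times the last term by $\frac1{2p}|\theta|^p+C|g|^p\rho_h^{-p/2}$. Together with (2), the change $\Delta\Psi$ in one iteration satisfies

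$$\rho\,\mathbb E\Delta\Psi\le\sum_xd_x(y_x-z_x)\mathbb Eg_x+\Psi+2\Psi_0+C\sum_xa_x\rho_x^{-p/2}d_x\mathbb E|g_x|^p .$$

Since $d_x\mathbb Eg_x=-\partial\Phi/\partial y_x$, convexity bounds the first sum by $-\mathrm{gap}(\phi)$.

For the last sum, note that $b(S_x)$ is the net flow of $f^*$ out of $S_x$. Jensen's inequality and $|\psi(t)|^p=|t|^q$ then give

$$d_x\mathbb E|g_x|^p\le C\sum_{e\in\partial S_x}u_e\big(|\nabla_e\phi^*|^q+|\nabla_e\phi|^q\big).$$

Each edge lies in at most $2\mu_h$ boundaries of rank $h$. By Part 2 of Lemma 3.3 and Part 2 of Fact 2.1, the last term is at most $(C\eta/C_2)(\mathcal V+\mathrm{gap}(\phi))$, where $C$ does not depend on $C_2$. Taking $C_2$ large gives

$$\rho\,\mathbb E\Delta\Psi\le-\tfrac12\mathrm{gap}(\phi)+\Psi+2\Psi_0+\eta\mathcal V .$$

Divide this inequality for iteration $t$ by $(1+1/\rho)^t$, which lies in $[1,3]$, and sum over $t=1,\dots,\rho$. The terms in $\Psi$ telescope. Since $\Psi\ge0$, the expected gap at a uniformly random iteration is at most $6(3\Psi_0+\eta\mathcal V)$. Finally, Part 1 of Lemma 3.3 gives $\mathbb E\Psi_0\le2\eta\mathcal V$.

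*Evaluating $\phi$.* In an iteration of rank $h$, we first compute the sums of $y$ along the paths to the root from all nodes of level above $h$. By (T1), this takes $O(1+\mu_h2^{-h^2}m)$ time. Each value $\phi(v)$ then takes $O(\mu_h)$ time to obtain.

Rank $h$ is picked $\rho_h$ times in expectation. By (T2) and Part 3 of Lemma 3.3, the total expected cost is $O(m\eta^{-2})$. The iteration in Step 3 is chosen in advance, so $\phi$ is written out in full only once.

*Drawing edges.* We cannot afford to list all the boundaries, so we draw samples in advance, starting from the edges. A draw has two steps.

1. Pick an edge $e$ and one of its endpoints $v$ with probability proportional to $u_e\sum\rho_x/d_x$. The sum is over the nodes $x$ with $v\in S_x$ and $e\in\partial S_x$.
2. Walk up from $v$ to pick one of these nodes with probability proportional to $\rho_x/d_x$.

This yields the pair $(x,e)$ with probability proportional to $\rho_xu_e/d_x$. After linear preprocessing, it takes $O(\mu_x)$ time. We make $4\sum_x\rho_x$ draws and store each edge with its node. The stored edges are independent and have the distribution required in Step 2(b). The expected cost is $O(\mathbb E\sum_x\rho_x\mu_x)=O(m\eta^{-2})$.

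The supply and the demand of samples at $x$ are binomial, with means $4\rho_x$ and $\rho_x$. By Chernoff bounds, $x$ runs out with probability at most $2e^{-\rho_x/3}$. In that case we scan the edges incident to $S_x$ once, and sample from $\partial S_x$ directly. The expected cost of these scans is $O(m\sum_h\mu_he^{-\rho_h/3})=O(m)$. ∎

### 5.2 Shrinking the Graph

Let $k$ be a large constant power of two. We first reduce the number of vertices, and then the number of edges.

**Lemma 5.1.** *Let $G$ have $n$ vertices and maximum degree at most 3. In expected linear time we can find a forest whose contraction $G'$ has at most $\max(1,n/k)$ vertices and maximum degree at most $12k$.*

*If $r'$ is the contraction of a demand $r$, then $\mathrm{OPT}_{G'}(r')\le\mathrm{OPT}_G(r)$. Any flow $f'$ meeting $r'$ extends in linear time to a flow that meets $r$ and costs at most $k^{O(1)}(\|f'\|+\mathrm{OPT}_G(r))$.*

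**Proof.** Root a maximum spanning tree $T$. Working from the leaves up, put a vertex in $Z$ and detach its remaining subtree whenever that subtree has more than $k$ vertices. If $Z$ ends up empty, put the root in it. Then $|Z|\le\max(1,n/k)$, and the components of $T-Z$ have at most $k$ vertices.

Identify the vertices of $Z$, and take a maximum spanning tree of the result that is contained in $T$. In $G$, this is a forest rooted at $Z$. The subtree $S$ below each of its edges $e$ has at most $k$ vertices, and $e$ is the heaviest edge of $\partial S$. Each component has at most $3k+1$ vertices, which bounds the degrees in $G'$.

Contraction cannot increase the optimum. To extend $f'$, route the unmet demand within each component along the forest. Let $f^*$ be optimal for $r$. The flow on $e$ is then at most $\sum_{e'\in\partial S}(|f^*_{e'}|+|f'_{e'}|)$ in absolute value. This sum has at most $3k$ terms, and each has $u_{e'}\le u_e$. Each edge $e'$ appears in at most $2k$ such sums. The bound on the cost follows. ∎

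Next we sample the edges of $G'$ by their stretch in a few discounted trees. The difficulty is that the sampling error depends on these trees, while (T3) applies only to a function fixed in advance. We therefore measure the error using further trees that appear only in the analysis.

**Lemma 5.2.** *Let $G'$ have at most $3m$ edges, between $2$ and $2m/k$ vertices, and maximum degree at most $12k$. In expected $O(m)$ time we can sample a connected spanning subgraph $G''$ with at most $Cm\log^5k/k$ edges in expectation, such that every fixed demand $r$ has*

$$\mathbb E\,\mathrm{OPT}_{G''}(r)\le Ck\,\mathrm{OPT}_{G'}(r).$$

*Here $C$ does not depend on $k$.*

**Proof.** Let $H=\text{Sparsify}(G',k)$, which has $m_H=O(m\log k/k)$ edges. We use the parameters $a_h$ and $\rho_h$ with $\eta=1$. For a discounted tree $T$ of $H$, let $d_x=\mathrm{cut}_H(S_x)$ and $d'_x=\mathrm{cut}_{G'}(S_x)$. For nodes $x$ of $T$ and edges $e$ of $G'$, define

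$$N_x=\rho_x\max(1,d'_x/d_x)^2,\qquad \mathrm{str}_T(e)=u_e\sum_{x:\,e\in\partial S_x}\frac{N_x}{d'_x}.$$

Here and below, $u_e$ and $\partial S_x$ refer to $G'$.

Sample $R=\lceil p\rceil+1$ independent discounted trees $T_1,\dots,T_R$ of $H$. Select each edge independently with probability

$$\pi_e=\min\Big(1,\ \frac1k+\sum_{i\le R}\mathrm{str}_{T_i}(e)\Big).$$

Let $G''$ consist of the selected edges and the edges of $H$, all with their weights in $G'$. The construction takes expected $O(m)$ time.

*The size.* We have $\sum_e\mathrm{str}_T(e)=\sum_xN_x$. A set of rank $h$ has at most $s_h=12k\cdot2^{4(h+1)^2}$ incident edges in $G'$.

Apply Lemma 4.3 with $\tau=3$. The ratio $d'_x/d_x$ is always at most $s_h$. It is $O(\log k\log s_h)$ unless $S_x$ is incident to an $s_h$-bad edge, and each edge is incident to at most $2\mu_h$ sets of rank $h$. Therefore

$$\mathbb E\sum_xN_x\le C\sum_h\rho_h\mu_h\big(2^{-h^2}m_H\log^2k\,\log^2s_h+m\,s_h^{-3}\,s_h^2\big).$$

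By Part 3 of Lemma 3.3, this is at most $Cm\log^5k/k$. The bound on the size follows.

*The cost.* Condition on $H$, and let $f$ be the optimal flow for $r$ in $G'$. Write $f=\hat f+\tilde f$, where $\hat f_e=f_e/\pi_e$ on the selected edges and $\hat f_e=0$ elsewhere. The flow $\hat f$ lies in $G''$, and $\|\hat f\|\le k\|f\|$.

Let $\nu$ be the demand met by $\tilde f$. The weights of $H$ are at most $2k$ times those of $G'$, so $\mathrm{OPT}_{G''}(\nu)\le2k\,\mathrm{OPT}_H(\nu)$. It remains to show that $\mathbb E\,\mathrm{OPT}_H(\nu)\le C\|f\|$.

Let $T'_1,T'_2,\dots$ be further independent discounted trees of $H$, drawn from the same distribution. Let $i(e)$ be the least $i$ with

$$\mathrm{str}_{T'_i}(e)\le\max_{j\le R}\mathrm{str}_{T_j}(e).$$

If $i(e)\ge i$, then each of the first $i-1$ new stretches exceeds all $R$ old ones. By exchangeability,

$$\Pr[i(e)\ge i]\le\binom{R+i-1}{R}^{-1}\le R!\,i^{-R}.\tag{3}$$

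Write $\nu=\sum_i\nu_i$, where $\nu_i$ is the demand met by the restriction of $\tilde f$ to the edges with $i(e)=i$.

Choose $\phi$ with $\|\phi\|_H=1$ and $\nu^T\phi=\mathrm{OPT}_H(\nu)$. This $\phi$ is independent of every $T'_i$. Let $z_x$ be its coefficients in $T'_i$, so that $\nu_i^T\phi=\sum_xz_x\nu_i(S_x)$. Hölder's inequality gives

$$\mathbb E|\nu_i^T\phi|\le\Big(\mathbb E\sum_xa_x^{1-q}d_x|z_x|^q\Big)^{1/q}\Big(\mathbb E\sum_xa_xd_x^{1-p}|\nu_i(S_x)|^p\Big)^{1/p}.\tag{4}$$

The first factor is at most 2, by Part 1 of Lemma 3.3.

For the second factor, condition on all the trees. Let $I_x$ be the set of edges $e\in\partial S_x$ with $i(e)=i$ and $\pi_e<1$. Then $\nu_i(S_x)=\sum_{e\in I_x}\pm\tilde f_e$ is a sum of independent mean-zero variables. Each $e\in I_x$ satisfies $\pi_e\ge\mathrm{str}_{T'_i}(e)\ge u_eN_x/d'_x$. Rosenthal's inequality gives

$$\begin{aligned}
\mathbb E|\nu_i(S_x)|^p&\le C\Big(\frac{d'_x}{N_x}\sum_{e\in I_x}\frac{f_e^2}{u_e}\Big)^{p/2}+C\Big(\frac{d'_x}{N_x}\Big)^{p-1}\sum_{e\in I_x}u_e^{1-p}|f_e|^p\\
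&\le C\,(d'_x)^{p-1}N_x^{-p/2}\sum_{e\in I_x}u_e^{1-p}|f_e|^p .
\end{aligned}$$

The second step uses Hölder's inequality with $\sum_{e\in I_x}u_e\le d'_x$, and the fact that $N_x\ge1$.

By the choice of $N_x$, we have $(d'_x/d_x)^{p-1}N_x^{-p/2}\le\rho_x^{-p/2}$. Sum over $x$ using Part 2 of Lemma 3.3, and then average over the trees using (3). This shows that the second factor in (4) is at most

$$C\Big(\sum_e\Pr[i(e)=i]\;u_e^{1-p}|f_e|^p\Big)^{1/p}\le C\,i^{-R/p}\|f\| .$$

Since $R>p$, summing over $i$ gives $\mathbb E\,\mathrm{OPT}_H(\nu)\le C\|f\|$. ∎

**Proof of Lemma 3.5.** Pass to $\hat G$ using Fact 2.2, and contract it using Lemma 5.1. If only one vertex remains, let that be $G''$. Otherwise, apply Lemma 5.2. Choose the constant $k$ so that $C\log^5k/k\le1/40$. All the losses in cost are then constants. ∎

### 5.3 Returning a Flow

In the following routine, $c$ is a small constant.

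> **Route**$(G,b,\epsilon)$
>
> 1. If $b=0$, return the zero flow.
> 2. Let $\phi=\text{Potentials}(G,b,c\epsilon^p)$, and let $r$ be the part of $b$ left unmet by $f(\phi)$.
> 3. Compute $G''$ and $r''$ by Lemma 3.5. If $G''$ has more than $m/4$ edges, start over.
> 4. Compute $\text{Route}(G'',r'',1)$ and convert the result to a flow meeting $r$. Add $f(\phi)$ to it, and call the sum $f$.
> 5. If $\|\phi\|_G>0$ and $\|f\|\le(1+\epsilon)\,b^T\phi/\|\phi\|_G$, return $f$ and $\phi$. Otherwise, start over.

**Proof of Theorem 1.1.** The returned flow meets $b$ exactly. The test in Step 5 certifies that $\|f\|\le(1+\epsilon)\mathrm{OPT}_G(b)$. So the output is always correct.

Consider one attempt, and let $\eta=c\epsilon^p$. By Lemmas 3.4 and 3.5 and Markov's inequality, each of the following holds with probability at least $9/10$:

- $\mathrm{gap}(\phi)\le C\eta\mathcal V$.
- $G''$ has at most $m/4$ edges.
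- $\mathrm{OPT}_{G''}(r'')\le10\Gamma\,\mathrm{OPT}_G(r)$.

Suppose all three hold. The flow $f^*-f(\phi)$ meets $r$, so Fact 2.1 gives

$$\mathrm{OPT}_G(r)\le\|f^*-f(\phi)\|\le C\eta^{1/p}\,\mathrm{OPT}_G(b).$$

The recursive call loses a factor of at most 2. So the converted flow costs at most $\Gamma(20\Gamma+1)\mathrm{OPT}_G(r)$, and

$$\|f\|\le(1+C\eta^{1/p})\,\mathrm{OPT}_G(b).$$

Part 3 of Fact 2.1 gives $b^T\phi/\|\phi\|_G\ge(1-C\eta)\mathrm{OPT}_G(b)$. For small enough $c$, the test in Step 5 therefore passes.

Thus the expected number of attempts is at most 2. Let $t_\epsilon(m)$ be the largest expected running time on graphs with at most $m$ edges. Then

$$t_\epsilon(m)\le2\big(Cm\epsilon^{-2p}+t_1(m/4)\big).$$

For $\epsilon=1$, this solves to $t_1(m)=O(m)$. Substituting back gives $t_\epsilon(m)=O(m\epsilon^{-2p})$. ∎

## References

- [AKPS19] D. Adil, R. Kyng, R. Peng, S. Sachdeva. Iterative refinement for $\ell_p$-norm regression. SODA 2019.
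- [BK96] A. Benczúr, D. Karger. Approximating $s$-$t$ minimum cuts in $\tilde O(n^2)$ time. STOC 1996.
- [CKLPPS22] L. Chen, R. Kyng, Y. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
- [CKPPR14] M. Cohen, R. Kyng, J. Pachocki, R. Peng, A. Rao. Preconditioning in expectation. arXiv, 2014.
- [CKR04] G. Călinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. SIAM J. Comput., 2004.
- [CMPPX14] M. Cohen, G. Miller, J. Pachocki, R. Peng, S. Xu. Stretching stretch. arXiv:1401.2454.
- [EGK+10] M. Englert, A. Gupta, R. Krauthgamer, H. Räcke, I. Talgam-Cohen, K. Talwar. Vertex sparsifiers: new results from old techniques. APPROX 2010.
- [FHHP11] W. Fung, R. Hariharan, N. Harvey, D. Panigrahi. A general framework for graph sparsification. STOC 2011.
- [FLL25] H. Fleischmann, G. Li, J. Li. Faster weak expander decompositions and approximate max flow. arXiv:2511.02943.
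- [Haj26] M. Hajiaghayi. Logarithmic embeddings into probabilistic spanning trees for distances and capacities. arXiv:2611.05189.
- [HT84] D. Harel, R. Tarjan. Fast algorithms for finding nearest common ancestors. SIAM J. Comput., 1984.
- [JS21] A. Jambulapati, A. Sidford. Ultrasparse ultrasparsifiers and faster Laplacian system solvers. SODA 2021.
- [KKT95] D. Karger, P. Klein, R. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. J. ACM, 1995.
- [KLOS14] J. Kelner, Y. T. Lee, L. Orecchia, A. Sidford. An almost-linear-time algorithm for approximate max flow in undirected graphs, and its multicommodity generalizations. SODA 2014.
- [KMP11] I. Koutis, G. Miller, R. Peng. A nearly-$m\log n$ time solver for SDD linear systems. FOCS 2011.
- [KPSW19] R. Kyng, R. Peng, S. Sachdeva, D. Wang. Flows in almost linear time via adaptive preconditioning. STOC 2019.
- [Mad10] A. Madry. Fast approximation algorithms for cut-based problems in undirected graphs. FOCS 2010.
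- [NY83] A. Nemirovski, D. Yudin. *Problem Complexity and Method Efficiency in Optimization.* Wiley, 1983.
- [Pen16] R. Peng. Approximate undirected maximum flows in $O(m\,\mathrm{polylog}(n))$ time. SODA 2016.
- [Räc08] H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. STOC 2008.
- [Ros70] H. Rosenthal. On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables. Israel J. Math., 1970.
- [She13] J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
- [Vau26] T. Vaughn. Cut-matching with attenuation: faster expander decompositions and approximate max flow. arXiv:2611.36753.
- [Vos91] M. Vose. A linear algorithm for generating random numbers with a given distribution. IEEE Trans. Software Eng., 1991.
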